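\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}

\newcommand{\OPT}{\mathsf{opt}}
\newcommand{\Late}{\mathsf{late}}
\newcommand{\tour}{\operatorname{tour}}
\newcommand{\credit}{\operatorname{credit}}
\newcommand{\net}{\operatorname{net}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\exc}{\operatorname{exc}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\eps}{\varepsilon}

\title{Managing a Reordering Buffer Online in Any Metric Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the \emph{reordering buffer problem}, requests for points of a metric space enter a buffer of size $k$ one at a time. Whenever the buffer is full, a server must travel to a buffered request and remove it. The goal is to minimize the distance traveled. Earlier competitive ratios for general metrics are either linear in $k$, or grow with the number of points $n$ or the aspect ratio $\Delta$.

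\medskip
We give a deterministic $O(\log^3 k)$-competitive algorithm for every metric space. To our knowledge, no ratio $o(k)$ depending on $k$ alone was known before, even on the line and with randomization. Together with a lower bound of Adamaszek, Czumaj, Englert and R\"acke, this shows that the optimal deterministic ratio is $(\log k)^{\Theta(1)}$.

\medskip
Gupta and Nagarajan removed the aspect ratio from online covering by lowering dual variables as the primal solution changes. Our rule for a moving server is loosely analogous: waiting requests earn dual credit, and the server's movement takes credit away. As a result, each unit of distance is charged at only $O(\log k)$ scales.
\end{abstract}

\section{Introduction}

Reordering buffers model systems that may postpone a bounded number of jobs to save on setup costs, such as paint shops and disk schedulers~\cite{RSW02,ERW10}. An instance consists of a metric space $(\mathcal M,d)$, a starting point for a server, an integer $k\ge2$, and a finite sequence of requests, each located at a point of $\mathcal M$. A request is \emph{pending} from its arrival until the server serves it by visiting its location. The next request arrives only when fewer than $k$ are pending, and all requests must be served in the end. An online algorithm sees a request only when it arrives. It is \emph{$\alpha$-competitive} if it travels at most $\alpha\cdot\OPT$, where $\OPT$ is the shortest distance achievable offline with the same buffer size.

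Serving requests in order of arrival is $O(k)$-competitive. On the uniform metric, ratios polylogarithmic in $k$ have been known since the problem was introduced~\cite{RSW02}. For general metrics, the best bounds we know of are $O(\log n\log k)$, randomized~\cite{ER17}, and $O(\log\Delta+\min\{\log n,\log k\})$, deterministic~\cite{KR17}. Here $n=|\mathcal M|$, and $\Delta$ is the ratio of the largest to the smallest positive distance. These bounds say nothing when the space is large compared with the buffer. It has been open, even for the line, whether a polylogarithmic ratio must depend on the space.

We show that it need not. Our main result (Theorem~\ref{thm:main}) is a deterministic $O(\log^3k)$-competitive algorithm for every metric space, finite or infinite, with no additive term. Deterministic algorithms have ratio $\Omega(\sqrt{\log k/\log\log k})$ already on uniform metrics~\cite{ACER11}, so only the exponent of the logarithm remains open. The earlier bounds are still better when $n$ or $\Delta$ is small. Our algorithm solves traveling salesman problems on the buffer exactly, and we make no claim about its running time.

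\medskip
{\bf Our Techniques.} The buffer imposes a covering constraint: among any $k$ requests that have arrived, one must be served before the next arrival. A dual solution for these constraints can be viewed as a clock that runs while the buffer is full. Each pending request earns credit as the clock runs, and a set of requests is served once its credit pays for the trip.

If credit only increases, it can be spent badly. Suppose the server is being drawn along a line, and requests wait ahead of it at many different distances. Each of them eventually pays for a detour, although the server would soon have passed it anyway. The same stretch of offline movement is then charged at every distance scale.

Gupta and Nagarajan~\cite{GN14} faced a similar obstacle for covering linear programs, where monotone duals lose the logarithm of the range of the coefficients. They lower old dual variables in proportion to each primal update, and obtain a bound in terms of the number of variables in a constraint. We seek a bound of the same kind, and our rule loosely resembles theirs, though we use none of their theorems. Our server has a base, called the \emph{root}, and we lower the credit of a set of requests in proportion to the root's recent displacement. A trip can then be wasted in the above way only if the root speeds up sharply after it. We prove that a path cannot do this at many scales at once (Lemma~\ref{lem:fluct}).

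Lowering credit creates a second difficulty: a moving root may leave requests behind that never pay for a trip. We therefore add \emph{sweeps}, which serve such requests while they are still close. The same lemma bounds their cost. Finally, the root moves only a $1/\operatorname{polylog}k$ fraction of the way toward the requests it serves. This lets us charge costs to the root's own path without circularity.

\medskip
{\bf Related Work.} Englert, R\"acke and Westermann~\cite{ERW10} gave the first polylogarithmic ratio for general metrics, $O(\log^2k\log n)$, by way of tree embeddings. It was improved by Englert and R\"acke~\cite{ER17}, and Kohler and R\"acke~\cite{KR17} gave the bound in terms of $\Delta$. These papers are the closest to ours. The idea that pending requests generate payments at a common rate, and the comparison of the contents of the two buffers (our Lemma~\ref{lem:dual}), come from this line of work.

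On $n$ evenly spaced points of a line, Khandekar and Pandit~\cite{KP10} obtained $O(\log^2n)$, and Gamzu and Segev~\cite{GS09} obtained $O(\log n)$. Bienkowski et al.~\cite{BBJ18} showed that shrinking the buffer by a constant factor can raise the optimum on this metric by a factor $\Omega(\log n)$. Our analysis relies on the online and offline buffers having exactly the same size.

\emph{Uniform and star metrics.} On the uniform metric the deterministic ratio is $O(\sqrt{\log k})$~\cite{ACER11}, and the randomized ratio is $\Theta(\log\log k)$~\cite{ACER11,AR13}. Englert and Westermann~\cite{EW05} gave an $O(\log k)$ bound for weighted stars.

\emph{Other sources of ideas.} Charging movement only within a band of distances (Section~\ref{sec:shell}) is similar to Touitou's analysis of online service with delay~\cite{Tou23}. Moving the root by a small fraction is a deterministic form of the coin-flipping rule for page migration~\cite{Wes94}. The potential in Lemma~\ref{lem:fluct} is a version of the truncated variation of a path. Summing deviations from straightness over all scales is in the spirit of Jones~\cite{Jon90}. All the facts we need are proved below.

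\section{An Algorithm for General Metrics}\label{sec:alg}

Embed $\mathcal M$ isometrically in the normed space $\ell_\infty(\mathcal M)$ by $x\mapsto d(x,\cdot)-d(x_0,\cdot)$, where $x_0$ is the starting point. We write $|\cdot|$ for the norm, and use the same symbol for a request and its location. We describe a virtual server that may move anywhere in this space. The real server visits the requests in the same order, and so travels no farther. It can postpone each visit until its own buffer is full.

For a point $p$ and a set $S$ of requests, let $\tour_p(S)$ be the length of a shortest closed walk from $p$ through $S$. This function is monotone and subadditive in $S$. A \emph{scale} is a number $2^j$ with $j\in\mathbb Z$, and $\log$ has base two. We use the parameters
\[
L=\lceil10^6\log k\rceil,\qquad C=5120L,\qquad K=\text{the least scale that is at least }10^6kL,
\]
and a number $\eps\in(0,1]$ of order $1/\log^3k$, fixed at the end. Note that $\log K=O(\log k)$. Until $\eps$ is fixed, the constants in $O(\cdot)$ do not depend on it.

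\medskip
{\bf Algorithm I.} We maintain a root $c$, initially the starting point, and a clock $z$, initially $0$. The server stays at the root, except for closed \emph{tours} on which it serves requests. A pending request located at the root is served at once, by a tour of length zero. Let $a_r$ be the clock value when request $r$ arrives.

The clock runs only while $k$ requests are pending. Whenever it reaches a positive multiple $t$ of a scale $\tau$, we perform a \emph{$\tau$-check}. Checks at the same clock value are performed from larger to smaller scales, and all of them precede the next arrival.

\begin{quote}
The $\tau$-check at clock value $t$:
\begin{itemize}
\item[(a)] Let $\delta$ be the distance from $c$ to its position at the previous $\tau$-check, or to its initial position if $t=\tau$. The \emph{candidates} are the pending requests with $a_r<t-\tau$. For a set $S$ of candidates, define
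\[
\credit(S)=\tau|S|-C\delta\,\ln\Bigl(1+\frac{K\cdot\tour_c(S)}{\tau}\Bigr).
\]
\item[(b)] If $\credit(S)-\tour_c(S)$ is positive for some $S$, choose $S$ maximizing it, and serve $S$ by a shortest tour. We call this a \emph{paid tour}.
\item[(c)] After a paid tour, move the root along a segment to $(1-\eps)c+\frac{\eps}{|S|}\sum_{r\in S}r$.
\end{itemize}
\end{quote}

The first term of the credit is the dual increase since the previous check, and the second is the dual decrease. The clock stands still while the root moves.

For each scale $D$ we mark \emph{anchors} $p_0,p_1,\dots$ on the root's path. The anchor $p_0$ is the starting point, and $p_{i+1}$ is the first position after $p_i$ at distance $D$ from $p_i$. The period from $p_i$ to $p_{i+1}$, or to the end of the run if there is no $p_{i+1}$, is \emph{epoch $i$} of scale $D$. During it the root stays within $D$ of $p_i$.

\begin{quote}
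When the root reaches the anchor $p_{i+13}$ of scale $D$ (larger scales first):
\begin{itemize}
\item[(a)] Let $R$ be the set of pending requests within distance $2D$ of $p_i$.
\item[(b)] If $R\ne\emptyset$, serve an inclusion-maximal set $S\subseteq R$ with $\tour_{p_i}(S)\le40D$, by going to $p_i$, making this tour, and returning to the root. We call this a \emph{$D$-sweep with index $i$}. It is \emph{saturated} if $S\neq R$.
\end{itemize}
\end{quote}

When the input ends, one \emph{final tour} of shortest length serves the remaining requests. Although there are infinitely many scales, a run consists of finitely many tours and root moves; see Appendix~\ref{app:finite}.

A $D$-sweep has length at most $66D$. Adding one request of $R$ to $S$ raises $\tour_{p_i}(S)$ by at most $4D$. Hence $S$ is nonempty, and a saturated sweep has $\tour_{p_i}(S)>36D$.

\begin{lemma}\label{lem:check}
Consider a $\tau$-check with root position $c$ and displacement $\delta$. Let $S$ be the set it serves, possibly empty, and let $X=\tour_c(S)$.
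\begin{itemize}
\item[(i)] Every set $G$ of candidates disjoint from $S$ satisfies $\tau|G|\le\tour_c(G)+C\delta\ln(1+Kk)$.
\item[(ii)] We have $X\le k\tau$. Suppose that $X\ge\tau/K$, and put $v=(X/2+C\delta/4)/\tau$. Then every $B\subseteq S$ with $\tour_c(B)\le X/2$ has $|S\setminus B|\ge v$. In particular, $1/(2K)\le v\le|S|\le k$.
\end{itemize}
\end{lemma}
\begin{proof}
The set $S$ maximizes $\tau|S|-g(\tour_c(S))$, where $g(x)=x+C\delta\ln(1+Kx/\tau)$. The function $g$ is increasing and concave with $g(0)=0$, so it is subadditive.

Comparing $S$ with $S\cup G$ gives $\tau|G|\le g(\tour_c(G))$. This proves (i) if $\tour_c(G)\le k\tau$. Otherwise (i) follows from $|G|\le k$.

Comparing $S$ with $\emptyset$ gives $X\le\tau|S|\le k\tau$. Comparing $S$ with $B$ gives
\[
\tau|S\setminus B|\ \ge\ g(X)-g(X/2)\ \ge\ X/2+C\delta\ln(4/3)\ \ge\ v\tau,
\]
where we used $KX/\tau\ge1$. Taking $B=\emptyset$ gives $v\le|S|$.
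\end{proof}

For the analysis, fix an optimal offline schedule and run it alongside the algorithm. Right after each arrival, the offline server moves along segments and serves requests until it has fewer than $k$ pending. It serves its remaining requests just before our final tour. We say that it \emph{visits} $r$ when it serves $r$.

We parametrize the joint run by a real variable $s$, called the \emph{moment}. The root $c(s)$, the offline server $q(s)$ and the clock $z(s)$ are continuous and piecewise linear in $s$, and only one of them changes at a time. Arrivals and tours are instantaneous. An \emph{interval} always means a closed interval of moments. Let
\[
y(s)=q(s)-c(s),\qquad P=\text{the length of the root's path},\qquad \Lambda=\OPT+P.
\]
Let $T$ be the total length of all tours, including sweeps. The algorithm's cost is at most $T+P$. A paid tour of length $X$ moves the root by at most $\eps X/2$, so
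\begin{equation}\label{eq:P}
P\le\eps T/2.
\end{equation}

\begin{lemma}\label{lem:leave}
Suppose that $r$ is pending at moment $s$, with $|r-c(s)|\le D$ for a scale $D$. Suppose also that $r$ is not served before a later moment $s'$ with $|c(s')-c(s)|>14D$. Then a saturated $D$-sweep occurs in $[s,s']$.
\end{lemma}
\begin{proof}
Let $s$ lie in epoch $i$ of scale $D$, so that $|r-p_i|\le2D$. Until it reaches $p_{i+13}$, the root stays within $13D$ of $p_i$, and hence within $14D$ of $c(s)$. So it reaches $p_{i+13}$ strictly before $s'$. At that moment $r$ belongs to $R$ and is not served.
\end{proof}

Let $e_r$ and $o_r$ be the clock values at which the algorithm and the offline server serve $r$. Let $Z$ be the final clock value. Our measure of how far the algorithm lags behind is
\[
\Late=\sum_r\max\{e_r-o_r,\,0\}.
\]

\begin{lemma}\label{lem:dual}
We have $\sum_r(e_r-a_r)\le k\cdot\Late$ and $\sum_r|e_r-o_r|\le2\cdot\Late$.
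\end{lemma}
\begin{proof}
While the clock runs, the algorithm has $k$ pending requests and the offline server has at most $k-1$. Thus $\sum_r(e_r-a_r)=kZ$ and $\sum_r(o_r-a_r)\le(k-1)Z$. Subtracting gives $\sum_r(e_r-o_r)\ge Z\ge0$. Therefore $Z\le\Late$, and the negative terms of the last sum have total absolute value at most $\Late$.
\end{proof}

Call a request \emph{alive} from its arrival until both servers have served it. At most $2k$ requests are alive at any moment. Writing $P_r$ for the distance the root travels while $r$ is alive, we get
\begin{equation}\label{eq:alive}
\sum_rP_r\le2kP.
\end{equation}

\section{Charging Only Logarithmically Many Scales}\label{sec:tools}

We cannot afford to charge a piece of movement at every scale. This section gives two kinds of charge that sum over all scales to $O(\log k)\Lambda$. A family of intervals has \emph{overlap $h$} if every moment lies in at most $h$ of its members. A finite family of overlap $h$ splits into $h$ families of disjoint intervals.

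\subsection{Movement at a Given Separation}\label{sec:shell}

For a scale $\tau$ and a set $E$ of moments, let $\mu_\tau(E)$ be the total distance traveled by $c$ and $q$ during those moments of $E$ at which
\[
\tau/K^2\le|y|\le K^2\tau.
\]
Each moment satisfies this condition for $O(\log k)$ scales. So if $\mathcal E_\tau$ is a family of sets of moments with overlap $h$ for each scale $\tau$, then
\begin{equation}\label{eq:shell}
\sum_\tau\sum_{E\in\mathcal E_\tau}\mu_\tau(E)=O(h\log k)\,\Lambda.
\end{equation}
The next lemma says that, apart from such movement, the offline server follows the root.

\begin{lemma}\label{lem:shadow}
Let $s_0\le\dots\le s_b$ be moments in an interval $E$, with $b\le k$. Put
\[
\pi=\sum_{j=1}^b|q(s_j)-q(s_{j-1})|,\qquad \varphi=\sum_{j=1}^b|c(s_j)-c(s_{j-1})|.
\]
If $|y|\le K^2\tau/2$ at some moment of $E$, then
$\min\{\pi,\,K^2\tau/2\}\le\varphi+\mu_\tau(E)+2k\tau/K^2$.
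\end{lemma}
\begin{proof}
We may assume that $\mu_\tau(E)<K^2\tau/2$. Then $|y|\le K^2\tau$ throughout $E$. Consider $I=[s_{j-1},s_j]$. If $|y|\ge\tau/K^2$ throughout $I$, then $|y(s_j)-y(s_{j-1})|\le\mu_\tau(I)$. Otherwise, use the first and last moments of $I$ with $|y|\le\tau/K^2$ to get $|y(s_{j-1})|+|y(s_j)|\le\mu_\tau(I)+2\tau/K^2$. Since $q=c+y$, summing over $j$ proves the lemma.
\end{proof}

\subsection{Changes of Speed and Direction}

Fix a speed $u\ge0$. For an interval $E=[s,s']$, define
\[
\net_u(E)=|c(s')-c(s)|-u\,\bigl(z(s')-z(s)\bigr).
\]
If $E$ is cut into consecutive pieces, then $\net_u(E)$ is at most the sum of their values of $\net_u$. Let $\val_u(E)\ge0$ be the maximum of $\sum_I\net_u(I)$ over families of at most $K$ subintervals of $E$ with disjoint interiors. The \emph{excess} of $E$ is
\[
\exc_u(E)=\min\{\val_u(E),\ \val_u(E)-\net_u(E)\}.
\]
Thus $\exc_0(E)$ measures how far the root's path in $E$ is from being straight. For $u>0$, the excess is also large when the root moves much faster than $u$ in one part of $E$ and much slower in another.

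\begin{lemma}\label{lem:fluct}
Fix $u\ge0$. For each scale $\tau$, let $\mathcal E_\tau$ be a finite family of intervals of overlap $h$. Suppose that each $E\in\mathcal E_\tau$ has a weight $\omega(E)$ with
\[
\tau/K^2\le\omega(E)\le K^2\tau\qquad\text{and}\qquad\omega(E)\le\exc_u(E).
\]
Then $\sum_\tau\sum_{E\in\mathcal E_\tau}\omega(E)=O(h\log k)\,P$.
\end{lemma}
\begin{proof}
It suffices to treat $h=1$. For $\eta>0$, let $N(\eta)$ be the maximum of $\sum_A(\net_u(A)-\eta)$ over finite families of intervals with disjoint interiors. The maximum is attained, because only families of at most $P/\eta$ intervals matter. The function $N$ is nonincreasing and takes values in $[0,P]$. We show that
\begin{equation}\label{eq:N}
N(\eta_2)-N(\eta_1)\ \ge\ \frac12\sum_{E\in\mathcal E_\tau}\omega(E),\qquad\text{where }\eta_1=2K^2\tau\text{ and }\eta_2=\frac{\tau}{4K^3}.
\end{equation}
Summed over all scales $\tau$, the left side telescopes to at most $P\log(8K^5)$, which gives the lemma.

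Let $\mathcal A$ attain $N(\eta_1)$. Reducing the penalty from $\eta_1$ to $\eta_2$ gains at least $|\mathcal A|K^2\tau$. At most $2|\mathcal A|$ members of $\mathcal E_\tau$ contain an endpoint of a member of $\mathcal A$ in their interior. The gain covers half of their total weight.

Every other $E\in\mathcal E_\tau$ either lies inside a member of $\mathcal A$, or has interior disjoint from all of them. In the first case, cut $E$ out of that member and insert a family attaining $\val_u(E)$. The sum of the $\net_u$ values rises by at least $\val_u(E)-\net_u(E)$. In the second case, just insert that family, and the sum rises by $\val_u(E)$. Either way it rises by at least $\omega(E)$, and the number of intervals rises by at most $K+1$. The additional penalty is at most $(K+1)\eta_2\le\omega(E)/2$. The members of $\mathcal E_\tau$ are disjoint, so we can make all these changes together. This proves~\eqref{eq:N}.
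\end{proof}

\section{The Competitive Ratio}\label{sec:analysis}

We bound the cost of the sweeps, then $\Late$, and then the cost of the paid tours. The last two bounds refer to each other, and the choices of $L$ and $\eps$ will let us combine them.

\subsection{The Cost of Sweeps}

\begin{lemma}\label{lem:sweeps}
The sum of the scales of all sweeps is $O(\log k)\Lambda$.
\end{lemma}
\begin{proof}
Put $m=2k+28$. For a scale $D$, let $s_i$ be the moment at which the root reaches $p_i$, with $s_i=s_0$ for $i<0$. Call an index $i$ \emph{returning} if some anchor $p_j$ of that scale has
\[
12\le|j-i|\le m\qquad\text{and}\qquad|p_i-p_j|\le6D.
\]
Consider a $D$-sweep with index $i$, serving the set $S$. Let $E_i=[s_{i-11},s_{i+12}]$. Let $F_i$ be the set of moments that lie in an epoch $j$ with $|j-i|\le m/2$ and satisfy $|q-p_i|\le3D$. Give the sweep the first of the following types that applies.
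\begin{enumerate}
\item Some $r\in S$ is visited in an epoch $j$ with $|j-i|>m/2$.
\item The index $i$ is returning.
\item $\mu_D(F_i)\ge D/64$.
\item $\mu_D(E_i)>D$ or $\exc_0(E_i)>D$.
\item None of the above.
\end{enumerate}

\emph{Type 1.} The request $r$ is alive from its visit to the moment $s_{i+13}$, or the other way around. So $P_r\ge(m/2-14)D=kD$. Each request is served by at most one sweep. By~\eqref{eq:alive}, these sweeps contribute at most $2P$.

\emph{Type 2.} For each returning $i$, take the interval of indices between $i$ and a corresponding $j$. For each $D$, choose a minimal subfamily with the same union; no index lies in three of its members. Consider a member with endpoints $i$ and $j$. It contains at most $2|j-i|$ indices. The interval between $s_i$ and $s_j$ has $\val_0\ge|j-i|D$ and $\net_0\le6D$, so its excess is at least $|j-i|D/2$. Apply Lemma~\ref{lem:fluct} with $u=0$, $h=2$ and these weights. The contribution is $O(\log k)P$.

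\emph{Type 3.} Suppose that $F_i$ and $F_{i'}$ share a moment. Then $|i-i'|\le m$ and $|p_i-p_{i'}|\le6D$. As $i$ is not returning, $|i-i'|<12$. So these sets have overlap at most $12$ for each $D$, and~\eqref{eq:shell} bounds the contribution by $O(\log k)\Lambda$.

\emph{Type 4.} The intervals $E_i$ have overlap $O(1)$ for each $D$. By~\eqref{eq:shell} and Lemma~\ref{lem:fluct}, the contribution is $O(\log k)\Lambda$.

For the last type we use a claim that is proved below.

\begin{claim}\label{cl:five}
A $D$-sweep of type 5 with index $i$ is not saturated, and a saturated $(D/32)$-sweep occurs in $[s_{i-11},s_{i+13}]$.
\end{claim}

Charge each sweep of type 5 to such a saturated sweep. The latter has one of the types 1--4, and is charged $O(1)$ times. So type 5 also contributes $O(\log k)\Lambda$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{cl:five}]
Let $r\in S$ be visited at moment $\sigma$, in epoch $j$. Then $|q(\sigma)-p_i|\le2D$, and $|j-i|\le m/2$ since type 1 does not apply.

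We first show that $|y(\sigma)|\le D/32$. Suppose not. Starting from $\sigma$, move forward toward $s_{i+2}$ if $\sigma\le s_{i+1}$, and backward toward $s_i$ otherwise. The root travels at least $D$ over this range, so we can stop when $c$ and $q$ together have traveled $D/64$. All the moments passed belong to $F_i$. They also satisfy $D/64\le|y|\le(m/2+4)D\le K^2D$. Hence $\mu_D(F_i)\ge D/64$, which contradicts the exclusion of type 3.

It follows that $|p_j-p_i|\le D+D/32+2D\le6D$. Since $i$ is not returning, $|j-i|\le11$. Thus every request of $S$ is visited during $E_i$.

Apply Lemma~\ref{lem:shadow} to $E_i$, the scale $D$, and the moments of these visits. Since type 4 does not apply,
\[
\varphi\le\val_0(E_i)=\net_0(E_i)+\exc_0(E_i)\le24D\qquad\text{and}\qquad\mu_D(E_i)\le D.
\]
So the path through $S$ in the order of the visits has length $\pi\le26D$. Joining its ends to $p_i$ gives $\tour_{p_i}(S)\le30D$. The sweep is therefore not saturated.

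Finally, take any $r\in S$, visited at a moment $\sigma\le s_{i+12}$. It is pending from $\sigma$ until $s_{i+13}$, and $|r-c(\sigma)|\le D/32$. One of $p_{i+12}$ and $p_{i+13}$ is at distance at least $D/2>14\cdot D/32$ from $c(\sigma)$. Lemma~\ref{lem:leave} gives the required saturated sweep.
\end{proof}

\subsection{The Lag Behind the Offline Server}

\begin{lemma}\label{lem:late}
$\Late\le1024\,T\log k+O(L\log^3k)\,\Lambda$.
\end{lemma}
\begin{proof}
Consider a request $r$ with $e_r>o_r$. Choose the scale $\tau$ with $2\tau<e_r-o_r\le4\tau$, and a multiple $t$ of $\tau$ with $o_r+\tau<t<e_r$. Since $a_r\le o_r$, the request is a candidate in the $\tau$-check at $t$, and that check does not serve it. Put the requests with the same pair $(\tau,t)$ into one \emph{group} $G$, and give it the weight $w_G=\tau|G|\in[\tau,k\tau]$. Then $\Late\le4\sum_Gw_G$.

Fix a group. Let $r_0$ be its first member to be visited. Let $W$ be the interval from this visit to the moment at which the algorithm serves $r_0$. This interval contains all the visits to $G$, and the $\tau$-checks at both $t-\tau$ and $t$. Its clock values lie in $(t-4\tau,t+4\tau)$. So for a fixed $\tau$, the intervals $W$ have overlap at most $8$.

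If the root travels at least $k^2\tau$ during $W$, then $w_G\le P_{r_0}/k$. By~\eqref{eq:alive}, such groups have total weight at most $2P$. Assume from now on that it travels less.

Let $X$ be the length of the tour that serves $r_0$. Let $\diam(W)$ be the diameter of the root's path during $W$. Put $H=4+C\ln(1+Kk)=O(L\log k)$, and note that $1024H\le K^2$. We claim that one of the following holds:
\begin{enumerate}
\item[(A)] $X\ge w_G/8$;
\item[(B)] $\exc_0(W)\ge w_G/16$ or $\mu_\tau(W)\ge w_G/16$;
\item[(C)] $\diam(W)\ge w_G/(8H)$, and $|y|\le K^2\tau/2$ at the start of $W$.
\end{enumerate}

Suppose first that $|y|>K^2\tau/2$ at the start of $W$. At the end of $W$ the root is then more than $K^2\tau/2-k^2\tau\ge k\tau$ away from $r_0$, so (A) holds.

Otherwise, apply Lemma~\ref{lem:shadow} to $W$ and the moments of the visits to $G$. Here $\varphi\le\val_0(W)\le\exc_0(W)+\diam(W)$. Let $c$ and $\delta$ be the root position and displacement in the check at $t$. We have
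\[
\delta\le\diam(W),\qquad|c-r_0|\le\diam(W)+X/2,\qquad\tour_c(G)\le2|c-r_0|+2\pi.
\]
Lemma~\ref{lem:check}(i), together with $w_G\le k\tau$, now gives
\begin{align*}
w_G&\le2|c-r_0|+2\min\{\pi,K^2\tau/2\}+C\delta\ln(1+Kk)\\
&\le X+2\exc_0(W)+2\mu_\tau(W)+H\diam(W)+4k\tau/K^2.
\end{align*}
The last term is at most $w_G/2$. So one of the other four is at least $w_G/8$, which proves the claim. We bound the total weight in each case.

\emph{Case (A).} Charge $w_G$ to the tour that serves $r_0$. A tour of length $X$ is charged by at most $8$ groups of each scale $\tau\le8X$, and each charges at most $\min\{8X,k\tau\}$. The total is at most $8\cdot8X(\log k+3)\le256X\log k$. So these groups have total weight at most $256\,T\log k$.

\emph{Case (B).} By Lemma~\ref{lem:fluct} with $u=0$, and by~\eqref{eq:shell}, these groups have total weight $O(\log k)\Lambda$.

\emph{Case (C).} Choose the scale $D$ with $256HD\le w_G<512HD$. Then $\diam(W)\ge32D$, so during $W$ the root gets at least $16D$ away from where it began.

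Suppose that $|y|>D$ at the start of $W$. Until $c$ and $q$ together have traveled $D/2$, we have $|y|\ge D/2\ge\tau/(1024H)\ge\tau/K^2$ and $|y|\le K^2\tau$. Hence $\mu_\tau(W)\ge D/2$. By~\eqref{eq:shell}, such groups have total weight $O(H\log k)\Lambda$.

Suppose instead that $|y|\le D$ at the start of $W$. Then $r_0$ is within $D$ of the root, so Lemma~\ref{lem:leave} gives a saturated $D$-sweep in $W$. Charge $w_G=O(HD)$ to it. Since $256HD/k\le\tau<512HD$, a sweep is charged by $O(\log k)$ scales $\tau$, and by at most $8$ groups of each. By Lemma~\ref{lem:sweeps}, such groups have total weight $O(H\log^2k)\Lambda=O(L\log^3k)\Lambda$.

Adding the cases and multiplying by $4$ proves the lemma.
\end{proof}

\subsection{The Cost of Paid Tours}

\begin{lemma}\label{lem:paid}
The total length of the paid tours is at most
\[
\frac{231}{L}\,\Late+O(L\log^2k)\,\Lambda+\frac{20}{\eps}\,\OPT.
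\]
\end{lemma}
\begin{proof}
Consider a paid tour made by the $\tau$-check at clock value $t$ and moment $s$. Let it serve $S$, have length $X$, and let $\delta$ be the displacement in that check. When $X\ge\tau/K$, take $v$ from Lemma~\ref{lem:check}(ii) and define
\[
\theta=LX/v\le2L\tau,\qquad B=\{r\in S:|o_r-t|\le\theta\},\qquad W=\{s':|z(s')-t|\le\theta\}.
\]
The interval $W$ contains $s$ and the visits to $B$. Arrange these moments in order, and define $\pi$ and $\varphi$ for them as in Lemma~\ref{lem:shadow}. Give the tour the first of the following types that applies.
\begin{enumerate}
\item $X<\tau/K$.
\item $|S\setminus B|\ge v/10$.
\item $\pi\le X/20$.
\item $\varphi<X/80$.
\item $\varphi\ge X/80$.
\end{enumerate}
Let $T_j$ be the total length of the paid tours of type $j$. For types 3--5 we have $|S\setminus B|<v/10\le|S|/10$. By Lemma~\ref{lem:check}(ii), this implies
\begin{equation}\label{eq:B}
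\tour_{c(s)}(B)>X/2.
\end{equation}

\emph{Type 1.} The tour serves a request with $e_r-a_r>\tau>KX$. By Lemma~\ref{lem:dual}, $T_1\le k\cdot\Late/K\le\Late/L$.

\emph{Type 2.} Here $\sum_{r\in S}|e_r-o_r|\ge\theta v/10=LX/10$. By Lemma~\ref{lem:dual}, $T_2\le20\cdot\Late/L$.

\emph{Type 3.} We show that such a tour moves the root toward the offline server. Let $x=|y(s)|$. Since $\tour_{c(s)}(B)\le2x+2\pi$, inequality~\eqref{eq:B} gives $x\ge X/5$, and so $\pi\le x/4$. Every request of $B$ is within $\pi$ of $q(s)$. Every request of $S$ is within $x+X/2\le3.5x$ of $q(s)$. So the average distance from $S$ to $q(s)$ is at most $x/4+0.35x=0.6x$. By convexity of the norm, step~(c) decreases $|y|$ by at least $0.4\eps x\ge\eps X/20$.

Any other paid tour of length $X$ increases $|y|$ by at most $\eps X/2$. The offline server's moves increase it by at most $\OPT$ in total. Since $|y|$ starts at zero and stays nonnegative,
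\begin{equation}\label{eq:T3}
T_3\le\frac{20}{\eps}\,\OPT+10\,(T_1+T_2+T_4+T_5).
\end{equation}

\emph{Type 4.} By~\eqref{eq:B}, the set $B$ is nonempty. At the visit to any of its members, $|y|\le X/2+\varphi\le X\le K^2\tau/2$. Also $2k\tau/K^2\le2kX/K\le X/80$. Lemma~\ref{lem:shadow} therefore gives
\[
\mu_\tau(W)\ge X/20-X/80-X/80=X/40.
\]
For a fixed $\tau$, the intervals $W$ have overlap $O(L)$. By~\eqref{eq:shell}, $T_4=O(L\log k)\Lambda$.

\emph{Type 5.} This is where the dual decrease is used: the root is fast during $W$, but it was slow between the last two $\tau$-checks. Let $u$ be the scale with
\[
\frac{v}{640L}<u\le\frac{v}{320L}.
\]
Since $1/(2K)\le v\le k$, there are $O(\log k)$ possible values of $u$. The clock advances by at most $2\theta$ during $W$, and $2\theta u\le X/160$. Hence
\begin{equation}\label{eq:fast}
\val_u(W)\ge\varphi-2\theta u\ge X/160.
\end{equation}
Let $I$ be the interval from the previous $\tau$-check to this one. The definition of $v$ gives $\delta\le4v\tau/C=v\tau/(1280L)$ and $X\le2v\tau$. Hence
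\begin{equation}\label{eq:slow}
\net_u(I)=\delta-u\tau\le-\frac{v\tau}{1280L}\le-\frac{X}{2560L}.
\end{equation}

Fix $u$. For each $\tau$, divide the $\tau$-checks into blocks of $L$ consecutive checks. Consider a block that makes tours of type 5 with this value of $u$, and let $Y$ be their total length. There are at most $L$ of them, so $\tau/K\le Y\le Lk\tau$. Let $E$ be the interval of moments whose clock value is within $2L\tau$ of that of some check in the block. It contains the intervals $W$ and $I$ of all these tours.

Applying~\eqref{eq:fast} to the longest of the tours gives $\val_u(E)\ge Y/(160L)$. The intervals $I$ have disjoint interiors, and removing them from $E$ leaves at most $L+1\le K$ pieces. So $\net_u(E)\le\val_u(E)+\sum_I\net_u(I)$, and~\eqref{eq:slow} gives $\val_u(E)-\net_u(E)\ge Y/(2560L)$. Therefore
\[
\exc_u(E)\ge\frac{Y}{2560L},\qquad\text{and}\qquad\frac{\tau}{K^2}\le\frac{Y}{2560L}\le K^2\tau.
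\]
For a fixed $\tau$, the intervals $E$ have overlap $O(1)$. By Lemma~\ref{lem:fluct}, the values $Y$ sum to $O(L\log k)P$. Summing over $u$ gives $T_5=O(L\log^2k)P$.

By~\eqref{eq:T3}, the total length is at most $11(T_1+T_2+T_4+T_5)+20\cdot\OPT/\eps$. Substituting the bounds above proves the lemma.
\end{proof}

We now combine the three bounds. The sweeps have total length $O(\log k)\Lambda$ by Lemma~\ref{lem:sweeps}. The final tour has length at most $2\Lambda$, since the root's path and the offline path together connect the root to every request. Substitute Lemma~\ref{lem:late} into Lemma~\ref{lem:paid}, and use $231\cdot1024\log k\le L/4$ and $L=O(\log k)$. We obtain
\[
T\ \le\ \frac T4+\beta\,\Lambda\log^3k+\frac{20}{\eps}\,\OPT
\]
for an absolute constant $\beta\ge1$ that does not depend on $\eps$. Fix $\eps=1/(\beta\log^3k)$. By~\eqref{eq:P},
\[
\beta\,\Lambda\log^3k=\frac{\OPT+P}{\eps}\le\frac{\OPT}{\eps}+\frac T2.
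\]
Since $T$ is finite, it follows that $T\le84\cdot\OPT/\eps$. The algorithm's cost is at most $T+P\le2T$, which proves our main result.

\begin{theorem}\label{thm:main}
On every metric space, Algorithm~I is a deterministic $O(\log^3k)$-competitive online algorithm for the reordering buffer problem with buffer size $k\ge2$.
\end{theorem}

The algorithm needs no bound on the number of points, the aspect ratio, or the length of the request sequence.

\begin{thebibliography}{99}

\bibitem{ACER11}
A.~Adamaszek, A.~Czumaj, M.~Englert and H.~R\"acke.
Almost tight bounds for reordering buffer management.
In \emph{STOC}, 2011.

\bibitem{AR13}
N.~Avigdor-Elgrabli and Y.~Rabani.
An optimal randomized online algorithm for reordering buffer management.
In \emph{FOCS}, 2013.

\bibitem{BBJ18}
M.~Bienkowski, M.~B\"ohm, \L.~Je\.z, P.~Lasko\'s-Grabowski, J.~Marcinkowski, J.~Sgall, A.~Spyra and P.~Vesel\'y.
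Logarithmic price of buffer downscaling on line metrics.
\emph{Theoretical Computer Science}, 707, 2018.

\bibitem{ER17}
M.~Englert and H.~R\"acke.
Reordering buffers with logarithmic diameter dependency for trees.
In \emph{SODA}, 2017.

\bibitem{ERW10}
M.~Englert, H.~R\"acke and M.~Westermann.
Reordering buffers for general metric spaces.
\emph{Theory of Computing}, 6, 2010. Preliminary version in \emph{STOC}, 2007.

\bibitem{EW05}
M.~Englert and M.~Westermann.
Reordering buffer management for non-uniform cost models.
In \emph{ICALP}, 2005.

\bibitem{GS09}
I.~Gamzu and D.~Segev.
Improved online algorithms for the sorting buffer problem on line metrics.
\emph{ACM Transactions on Algorithms}, 6(1), 2009.

\bibitem{GN14}
A.~Gupta and V.~Nagarajan.
Approximating sparse covering integer programs online.
\emph{Mathematics of Operations Research}, 39(4), 2014. Preprint on arXiv, May 2012.

\bibitem{Jon90}
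P.~W. Jones.
Rectifiable sets and the traveling salesman problem.
\emph{Inventiones Mathematicae}, 102, 1990.

\bibitem{KP10}
R.~Khandekar and V.~Pandit.
Online and offline algorithms for the sorting buffers problem on the line metric.
\emph{Journal of Discrete Algorithms}, 8(1), 2010.

\bibitem{KR17}
M.~Kohler and H.~R\"acke.
Reordering buffer management with a logarithmic guarantee in general metric spaces.
In \emph{ICALP}, 2017.

\bibitem{RSW02}
H.~R\"acke, C.~Sohler and M.~Westermann.
Online scheduling for sorting buffers.
In \emph{ESA}, 2002.

\bibitem{Tou23}
N.~Touitou.
Improved and deterministic online service with deadlines or delay.
In \emph{STOC}, 2023.

\bibitem{Wes94}
J.~Westbrook.
Randomized algorithms for multiprocessor page migration.
\emph{SIAM Journal on Computing}, 23(5), 1994.

\end{thebibliography}

\appendix

\section{The Algorithm Is Well Defined}\label{app:finite}

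Algorithm~I refers to arbitrarily small scales, so we verify that it always has a next action. Requests at the root are served at once, and hence every remaining pending request is at positive distance from the root. A $\tau$-check can serve a request only if it lies within $k\tau/2$ of the root. A $D$-sweep can serve a request only if it lies within $15D$ of the root.

Suppose that the root is at rest. Then only checks above some positive scale can serve anything. These occur at a discrete set of clock values, with finitely many at each positive value. So if any later check serves a request, there is a first such check. Moreover, the clock cannot run forever without a service. For a large enough $\tau$, some $\tau$-check has $\delta=0$ and a candidate within distance less than $\tau/2$, and this check makes a paid tour.

Suppose that the root is moving along a segment. Consider any closed part of the move before it first meets a pending request. On this part, only sweeps above some positive scale are possible. The root's path so far has finite length, so these scales have finitely many anchors other than $p_0$ in total. Thus either there is a first sweep, or the root reaches a pending request or the end of the segment.

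Every tour before the final one serves at least one request, and the root moves only after a paid tour. A finite input therefore produces finitely many tours and root moves.

\end{document}
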